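\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\gp}[1]{\langle#1\rangle}
\newcommand{\ov}{\overline}
\newcommand{\sus}{\Sigma^{\infty}_{+}}
\newcommand{\act}{/\!/}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Defres}{Defres}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
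\DeclareMathOperator{\Indinf}{Indinf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trf}{trf}

\title{On the Whitehead group of an arbitrary finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the $2$-primary torsion in the Whitehead group of every finite group, by generators and relations. Together with theorems of Bass, Wall and Oliver, this completes the computation of $\Wh(G)$ for finite $G$. We treat the norm residue symbol as a natural transformation into a biset functor. The theorems of Witt--Berman and Roquette reduce its computation to a short list of groups, where we use topological cyclic homology.
\end{abstract}

\section{Introduction}

The Whitehead group $\Wh(G)=K_1(\Z G)/\gp{\pm g:g\in G}$ of a finite group $G$ classifies the $h$-cobordisms on a high-dimensional closed manifold with fundamental group $G$. It is finitely generated. Bass \cite{Bass} found its rank, and Wall \cite{Wall} showed that its torsion subgroup is $SK_1(\Z G)=\ker(K_1(\Z G)\to K_1(\Q G))$. The computation of this finite group is the subject of Oliver's book \cite{Oliver}, and it is organized around the extension
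\begin{equation*}
0\to Cl_1(\Z G)\to SK_1(\Z G)\to\bigoplus_pSK_1(\Z_pG)\to0.
\end{equation*}
Oliver determined the right-hand term for every $G$. For odd $p$ he also determined the $p$-part of the left-hand term and showed that the $p$-part of the extension splits (see \cite[Theorem~9.5, Chapters~12 and~13]{Oliver}).

The prime $2$ was left open. Abelian groups are treated in \cite{ADOS}, and \cite[Chapter~9]{Oliver} contains partial results and a conjecture for $2$-groups. For general $G$, \cite[Chapter~13]{Oliver} reduces the problem to a direct limit over the $2$-elementary subgroups, but does not compute its terms or its transition maps in general. Among later contributions, Bouc and Romero \cite{BR} express $Cl_1$ of a $p$-group of odd order in terms of a genetic basis, and Zhang \cite{Zhang} studies $K_2$ of $p$-adic group rings of abelian $p$-groups. For the role of the $2$-torsion in surgery theory see Hambleton and \"Unl\"u \cite{HU}.

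Here we compute the $2$-part for all finite groups. Let $x$ run over representatives of the elements of odd order in $G$, up to conjugation and squaring. Let $N_x$ be the stabilizer in $G$ of the set $\Delta_x=\{x,x^2,x^4,\dots\}$, let $P_x$ be a Sylow $2$-subgroup of $N_x$, and let $B_x$ be the groupoid of the action of $P_x$ on $\Delta_x$. In Section~\ref{sec:W} we write down homomorphisms
\begin{equation*}
\partial:\CC(B_x)\to\ZZ(B_x)\qquad\text{and}\qquad\Psi_x:\CC(B_x)\to C(G).
\end{equation*}
The groups $\CC(B_x)$ and $\ZZ(B_x)$ are finitely generated and are built from commuting pairs and the bar complex in degrees at most $3$. The finite group $C(G)$ is read off from the characters of $G$. No $K$-theory enters these definitions. Our main result is the following (see Theorem~\ref{thm:main}).

\begin{theorem}\label{thm:intro}
For every finite group $G$,
\begin{equation*}
Cl_1(\Z G)_{(2)}\cong C(G)\Big/\sum_x\Psi_x(\ker\partial).
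\end{equation*}
The group $SK_1(\Z G)_{(2)}$ is isomorphic to an explicitly described direct summand of
\begin{equation*}
\WW(G)=\Big(C(G)\oplus\bigoplus_x\ZZ(B_x)\Big)\Big/\big\langle\Psi_x(\xi)+\partial\xi:\xi\in\CC(B_x)\big\rangle.
\end{equation*}
\end{theorem}

\noindent For odd $p$, Oliver's relations are determinants attached to commuting pairs. At the prime $2$ the map $\Psi_x$ also involves a $3$-cocycle from quaternion sections, and Arf invariants and a $2$-cocycle from real sections. The last two interact with the automorphism $x\mapsto x^2$ of $B_x$. Example~\ref{ex:twisted} shows that some of the resulting relations are not induced from elementary subgroups. We do not claim that the isomorphism for $SK_1$ is natural in $G$.

Our strategy is the one by which McHugh \cite{McHugh} determined the cokernel of the map from the trivial source ring to the ring of $p$-rational characters. One regards the map as a transformation of biset functors, uses the Witt--Berman Theorem and characters of odd order to reach $2$-groups, and then detects the target on sections of Roquette type. The last step belongs to Bouc's theory of rational biset functors \cite{Bouc}. It was used in $K$-theory by Hambleton, Taylor and Williams \cite{HTW}. In our problem the domain is $K_2(\Z_2G)$, and we obtain generators for it from the theorem of B\"okstedt, Hsiang and Madsen \cite{BHM}. The use of the logarithm, of the Artin--Hasse formula and of wreath products follows Oliver's treatment of odd primes.

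\section{Characters and Norm Residue Symbols}

We first fix notation and collect the results that we quote. Let $R(G)$ be the ring of virtual characters of $G$ over $\ov\Q_2$, and let $\Z_2(1)$ be the inverse limit of the groups of $2^n$-th roots of unity. Set
\begin{equation*}
\mu(G)=\big(R(G)\otimes\Z_2(1)\big)_{\Gal(\ov\Q_2/\Q_2)}=\bigoplus_V\mu_V.
\end{equation*}
Here $V$ runs over the simple $\Q_2G$-modules, and $\mu_V$ is the group of $2$-power roots of unity in the center of $\End(V)$. Let $C(G)$ be the quotient of $\mu(G)$ obtained by taking coinvariants under $\Gal(\ov\Q/\Q)$ and killing the characters of real representations. The operations on characters make $\mu$ and $C$ into biset functors.

All spectra $THH$ and $TC$, and the $K$-theory of $2$-adic rings, are completed at $2$. The one exception is the fiber sequence in part (a) below. Signs that depend only on conventions are suppressed; they do not affect the isomorphism type of $\WW(G)$.

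\begin{theorem}\label{thm:oliver}
\textup{(See \cite[Chapters~3, 4, 6, 7 and~12]{Oliver})}
\begin{itemize}
\item[(a)] Norm residue symbols give an isomorphism $K_2(\Q_2G)\cong\mu(G)$, compatible with maps induced by bimodules. Write $\rho:K_2(\Z_2G)\to\mu(G)$ for the resulting map. The image of $K_2(\Z G)$ in $C(G)$ is zero, and there is an exact sequence
\begin{equation}\label{eq:oliver}
K_2(\Z_2G)\xrightarrow{\rho}C(G)\to SK_1(\Z G)_{(2)}\to SK_1(\Z_2G)\to0.
\end{equation}
Its second map is induced by the boundary map of the fiber sequence $K(\Z G)\to K(\Z_2G)\times K(\Z[\frac12]G)\to K(\Q_2G)$, and $SK_1(\Z[\frac12]G)$ has odd order.
\item[(b)] Let $H_2^{ab}$ denote the subgroup of $H_2$ coming from abelian subgroups. With $x$ as in the introduction,
\begin{equation*}
SK_1(\Z_2G)\cong\bigoplus_xH_0\big(N_x;H_2(C_G(x))/H_2^{ab}(C_G(x))\big)_{(2)}.
\end{equation*}
\item[(c)] Let $S$ be a $2$-group and put $\sq[h]=[h^2]$. Then $\Gamma=(1-\frac12\sq)\circ\log$ is a natural homomorphism from $K_1(\Z_2S)$ to the free $\Z_2$-module on the conjugacy classes of $S$. Its kernel is generated by $\pm S$ and $SK_1(\Z_2S)$. If $S_0$ has index $2$ and $a\in S\smallsetminus S_0$, then $\Gamma$ carries restriction to $S_0$ to the map sending $[h]$ to $[h]+[h^a]$ if $h\in S_0$ and to $[h^2]$ otherwise.
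\end{itemize}
\end{theorem}

Let $0\to A\to A'\to A''\to0$ be an extension of finite abelian $2$-groups and let $m$ be a power of $2$. Lifting and multiplying by $m$ gives a map $\delta_m:A''[m]\to A/mA$.

\begin{lemma}\label{lem:ext}
The maps $\delta_m$ determine the extension. If the Bockstein $a$ of $y\in K_2(\Z_2G;\Z/m)$ lies in $SK_1(\Z_2G)$, then the image $\rho(y)$ of $y$ in $K_2(\Q_2G;\Z/m)$ lies in $\mu(G)/m$. It represents $\delta_m(a)$ for the extension given by \eqref{eq:oliver}.
\end{lemma}

\begin{proof}
The first assertion holds because $\operatorname{Ext}(\Z/m,A)=A/mA$. The Bockstein of $\rho(y)$ vanishes, which gives the second. A lift of $a$ to $SK_1(\Z G)_{(2)}$ maps to $(a,0)\in K_1(\Z_2G)\oplus K_1(\Z[\frac12]G)$, which is the Bockstein of $(y,0)$. The last assertion is thus the usual compatibility of the fiber sequence in Theorem~\ref{thm:oliver}(a) with the Bockstein sequence.
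\end{proof}

A \textit{marked group} is a semidirect product $H=\gp{x}\rtimes P$ in which $x$ has odd order and $P$ is a $2$-group stabilizing $\Delta_x$. Morphisms of marked groups send $x$ to $x'$ and $P$ into $P'$. We write $S=C_P(x)$.

Call a $2$-group \textit{real} if it has order at most $2$ or is dihedral of order at least $8$. Call it \textit{complex} if it is cyclic of order at least $4$ or semidihedral, and \textit{quaternionic} if it is generalized quaternion. Groups of these three types are \textit{basic}. The faithful irreducible characters of a basic group $\ov S$ are conjugate over $\Q_2$. We write $\Phi$ for its faithful simple rational module, $F$ for the center of $\End(\Phi)$, and $\mu_F$ for the roots of unity in $F$. The corresponding component of $\rho$ is $\rho_\Phi:K_2(\Z_2\ov S)\to\mu_F$. The next lemma is a form of Roquette's theorem; compare \cite{HTW}.

\begin{lemma}\label{lem:roquette}
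Let $H$ be marked and let $V$ be a simple $\Q_2H$-module. There are a subgroup $P_V\leq P$, a quotient $\ov H=\gp{\bar x}\rtimes\ov P$ of $\gp{x}\rtimes P_V$, and a faithful simple $\Q_2\ov H$-module $\ov V$ such that $V\cong\Indinf\ov V$, $\End(V)=\End(\ov V)$, and $\ov S=C_{\ov P}(\bar x)$ is basic.
\end{lemma}

\begin{proof}
We use induction on $|H|$ and may assume that $V$ is faithful. Suppose that $S$ contains a four-group that is normal in $H$. The restriction of $V$ to it is not homogeneous. By Clifford theory $V$ is then induced, with the same endomorphism algebra, from a proper subgroup containing $x$. If there is no such four-group, then $S$ is cyclic or of maximal class \cite[Lemma~1.4]{Berkovich}, and so is basic.
\end{proof}

Fix these data for every $V$, and let $\omega$ be an irreducible constituent of the character of $\ov V$ on $\gp{\bar x}$. Put
\begin{equation*}
t_V=\sum_{y\in\Delta_{\bar x}}\omega(y)\in\Z_2.
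\end{equation*}
Define $\iota_V:\mu_F\to\mu_V$ by
\begin{equation*}
\chi\otimes\zeta\longmapsto\Indinf_{\ov H}^H\Ind_{\gp{\bar x}\times\ov S}^{\ov H}(\omega\chi)\otimes\zeta,
\end{equation*}
where $\chi$ is a faithful irreducible character of $\ov S$. This map is independent of the choice of $\omega$ and is invariant under $\ov P$. Since $\End(V)=\End(\ov V)$, the map $\Indinf$ identifies $\mu_{\ov V}$ with $\mu_V$. The projection $\mu(H)\to\mu_V$ is then the $\ov V$-component of $\Defres^H_{\ov H}$.

\section{The Group $\WW(G)$}\label{sec:W}

In this section we define the terms of Theorem~\ref{thm:intro}.

\subsection{Chains on a Groupoid}

Let $B$ be a finite groupoid with an automorphism $\varphi$, and let $\Ch_*(B)$ be its integral bar complex. Let $\ZZ(B)$ be the group of pairs $\sigma=(z,q)$ of the following kind: $z$ is a $2$-cycle, and $q$ consists of a function $H^1(B_0;\F_2)\to\F_2$ for each component $B_0$, with
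\begin{equation*}
q(u+v)+q(u)+q(v)+q(0)=\gp{u\cup v,z}.
\end{equation*}
A \textit{torus} in $B$ is an ordered pair $T=(g,h)$ of commuting automorphisms of an object. Put $z_T=[g|h]-[h|g]$. On the component of $T$, put $q_T(u)=1$ if $u(g)=u(h)=0$. All other values of $q_T$ are $0$.

Let $\CC(B)$ be the group of triples $\xi=(b,\sigma,\tau)$, where $b\in\Ch_3(B)$, $\sigma\in\ZZ(B)$, and $\tau=\sum n_TT$ is an integral combination of tori. Define
\begin{equation*}
\partial\xi=(\partial b,0)+(\varphi-1)\sigma+\sum n_T(z_T,q_T)\in\ZZ(B).
\end{equation*}
We call $\xi$ a \textit{cycle} if $\partial\xi=0$. The functions $q_{(g,1)}$ span the affine functions, so the $2$-part of the cokernel of $\partial$ is
\begin{equation*}
\KK(B)=\big(H_2(B)/\gp{(\varphi-1)H_2(B),\,z_T}\big)_{(2)}.
\end{equation*}
For a marked group $H$, let $B(H)$ be the action groupoid $\Delta_x\act P$. Its automorphism $\varphi$ squares the objects and fixes the elements of $P$.

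\subsection{The Map $\Psi$}\label{subsec:Psi}

Let $H$ be marked, let $B=B(H)$, and let $V$ be a simple $\Q_2H$-module. The $P$-set $P/P_V$ defines a covering $\widetilde B\to B$. A choice of coset representatives gives a functor $\alpha:\widetilde B\to\ov B=B(\ov H)$ commuting with $\varphi$. The transfer $\tr$ sends a simplex of $B$ to the sum of its lifts.

Let $T=(g,h)$ be a torus in $B$. Suppose that an orbit $O$ of $\gp{g,h}$ on $P/P_V$ consists of $k$ cycles of $h$, each of length $\ell$. Choose a point of $O$ and an integer $i$ such that $g^kh^i$ fixes it. Then $T_O=(g^kh^i,h^\ell)$ is a torus in $\widetilde B$. In the covering of $B\Z^2$ pulled back along $T$, the cycle $\tr z_T-\sum_Oz_{T_O}$ bounds a $3$-chain, which is unique up to a boundary. Let $e_T\in\Ch_3(\widetilde B)$ be its image. We let these choices depend only on the permutations induced by $g$ and $h$. For $\xi=(b,(z,q),\sum n_TT)$ set
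\begin{equation*}
\bar b=\alpha\Big(\tr b+\sum n_Te_T\Big),\qquad\bar z=\alpha(\tr z),\qquad\sum\bar n_TT=\sum_{T,O}n_T\,\alpha(T_O).
\end{equation*}
We now define $\Psi_V(\xi)\in\mu_F$ according to the type of $\ov S$. In the last two cases we identify $\mu_F=\{\pm1\}$ with $\F_2$.

\medskip\noindent\textit{Complex type.} Set
\begin{equation}\label{eq:cx}
\Psi_V(\xi)=\prod_{T=(g,h)}{\det}_F(-g\mid\Phi^h)^{(1+|\ov S|/2)\bar n_T}.
\end{equation}

\medskip\noindent\textit{Quaternionic type.} Here $H_2(\ov S)=0$, the group $H_3(\ov S)$ is cyclic of order $|\ov S|$, and all abelian subgroups of $\ov S$ are cyclic. Fix a cocycle $c\in Z^3(\ov B;\F_2)$ representing the nonzero class on each component. Let $\hat z$ be a $3$-chain bounded by $\bar z$. For $T=(g,h)$ let $\hat z_T$ be a $3$-chain of the cyclic group $\gp{g,h}$ bounded by $z_T$. Put $s(T)=1$ if $h\neq1$ and $\gp{g,h}$ has index $2$ in $\ov S$, and $s(T)=0$ otherwise. Set
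\begin{equation}\label{eq:qu}
\Psi_V(\xi)=c\Big(\bar b+(\varphi-1)\hat z+\sum\bar n_T\hat z_T\Big)+\sum\bar n_Ts(T).
\end{equation}
The class of $c$ is fixed by $\varphi$ and vanishes on $H_3$ of cyclic subgroups, so the choices of $\hat z$ and $\hat z_T$ do not matter.

\medskip\noindent\textit{Real type.} The module $\Phi$ is afforded by a virtual $\ov S$-set. We take a point if $\ov S=1$, and $\ov S/1-\ov S/\ov S$ if $|\ov S|=2$. In the dihedral case we take $\ov S/\gp{r}-\ov S/\gp{r}Z(\ov S)$, where $r$ lies in one of the two classes of noncentral involutions. One such choice on each component gives a virtual covering $\ov E$ of $\ov B$. Let $E$ be $\alpha^*\ov E$, regarded as a virtual covering of $B$. Define
\begin{align*}
\psi_E(g,h)&=\sum_O\log_2(\text{length of the cycles of $h$ in $O$}),\\
w_E(z,q)&=\sum_{B_0}\big((1+\deg E)q(0)+q(w_1)+\gp{w_2,z}\big).
\end{align*}
Here $O$ runs over the orbits of $\gp{g,h}$ on the fiber of $E$, and $w_1,w_2$ are the Stiefel--Whitney classes of the permutation representation of $E$ on the component $B_0$. In the dihedral case each component of $\ov B$ has $H_2=\Z/2$. Let $\epsilon:H_2(\ov B)\to\F_2$ be nonzero on exactly those components where $\ov E$ and $\varphi^*\ov E$ differ. Set
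\begin{equation}\label{eq:re}
\Psi_V(\xi)=\sum n_T\psi_E(T)+w_E(z,q)+\epsilon(\bar z).
\end{equation}

\begin{definition}
For a marked group $H$ put
\begin{equation*}
\Psi_H=\sum_Vt_V\,\iota_V\circ\Psi_V:\CC(B(H))\to\mu(H).
\end{equation*}
For a finite group $G$ put $H_x=\gp{x}P_x$, so that $B_x=B(H_x)$. Let $\Psi_x$ be $\Ind_{H_x}^G\circ\Psi_{H_x}$ followed by the projection onto $C(G)$.
\end{definition}

\section{Topological Cyclic Homology}

The aim of this section is to represent elements of $K_2(\Z_2G)$ by cycles. We identify a groupoid with its classifying space, write $LB$ for the free loop space, and write $\Omega_n$ for stably framed bordism localized at $2$. We abbreviate $\Omega_n(BS)$ to $\Omega_n(S)$, and similarly for other functors.

\subsection{Framed Manifolds}

An element of $\HH_n(B)=\Omega_n((LB)_{hS^1})$ is represented by a principal circle bundle over a closed framed $n$-manifold, with a map from its total space to $B$. Passing to the total space gives $\tot:\HH_n(B)\to\Omega_{n+1}(B)$. This map is induced by the circle transfer $\trf$ followed by evaluation $\ev:LB\to B$. Put
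\begin{align*}
Y(B)&=\operatorname{fib}\big(\tot:\Sigma\sus(LB)_{hS^1}\to\sus B\big),\\
X(B)&=\operatorname{fib}\big((\tot,\varphi-1):\Sigma\sus(LB)_{hS^1}\vee\sus B\to\sus B\big).
\end{align*}
Their homotopy groups lie in exact sequences $Y_n\to X_n\to\Omega_n$ and
\begin{equation*}
\HH_n\xrightarrow{\tot}\Omega_{n+1}\xrightarrow{j}Y_n\xrightarrow{\gamma}\HH_{n-1}\xrightarrow{\tot}\Omega_n.
\end{equation*}
By the Pontryagin--Thom construction, $Y_n(B)$ is the bordism group of framed $(n+1)$-manifolds over $B$ whose boundary is a circle bundle as above. For $X_n(B)$ the boundary has an additional part $\varphi\Sigma-\Sigma$, where $\Sigma$ is closed. The groups $\Omega_1(1)$, $\Omega_2(1)$ and $\Omega_3(1)$ are generated by $\eta=S^1$, by $S^1\times S^1$ and by the Hopf bundle, with their Lie framings. Hence
\begin{equation}\label{eq:point}
Y_{-1}(1)=\Z_{(2)},\qquad Y_0(1)=0,\qquad Y_1(1)\cong2\Z_{(2)},\qquad Y_2(1)=0.
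\end{equation}

For a $2$-group $S$, the module $\HH_0(S)$ is free on the conjugacy classes and
\begin{equation*}
\HH_1(S)=\bigoplus_{[h]}\big(\Z/2\oplus(C_S(h)/\gp{h})^{ab}\big).
\end{equation*}
We regard a torus $(g,h)$ as the Lie-framed $S^1\times S^1$ with holonomy $g$ along the base and $h$ along the fiber. It is the element $(1,g)$ of the summand of $h$, so tori generate $\HH_1$.

For a closed framed surface $\Sigma$ over $B$, let $q_\Sigma(u)$ be the Arf invariant of the framing twisted by $u$. This function is quadratic and its polarization is the cup product \cite{Atiyah}. For a torus it is $q_T$. The map $\Sigma\mapsto([\Sigma],q_\Sigma)$ is a $2$-local isomorphism
\begin{equation*}
\Omega_2(B)\cong\ZZ(B)/\partial\Ch_3(B).
\end{equation*}
Indeed it is onto, and the Atiyah--Hirzebruch spectral sequence bounds the order of its domain by that of its target.

Suppose that the vertex groups of $B$ are $2$-groups and that $\xi=(b,\sigma,\tau)$ satisfies $\partial\xi=m\sigma'$. Choose surfaces $\Sigma,\Sigma'$ representing $\sigma,\sigma'$, with homologies from their fundamental cycles to the given cycles. There is a framed $3$-manifold over $B$ with boundary $\tau+(\varphi-1)\Sigma-m\Sigma'$. Since $\Omega_3\to H_3$ is onto, we may take its fundamental chain to be homologous to $-b$. This manifold defines an element of $X_2(B;\Z/m)$ with Bockstein $j\sigma'$, which we call a \textit{realization} of $\xi$. In the same way a cycle has realizations in $X_2(B)$. Every element of $X_2(B)$ realizes some cycle, because tori generate $\HH_1$.

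\subsection{The Map to $K$-Theory}

By \cite{BHM} (see also \cite[Section~IV.3]{NS}), $TC(\Sph[G])$ is the $2$-completed fiber of
\begin{equation}\label{eq:BHM}
(\trf,\sq-1):\Sigma\sus(LBG)_{hS^1}\vee\sus LBG\to\sus LBG,
\end{equation}
where $\sq$ traverses a loop twice. This is natural in the space $BG$, and the projection to the second summand is the canonical map to $THH(\Sph[G])$. The map $TC(\Sph[G])\to TC(\Z_2G)$ is bijective on $\pi_1$ and surjective on $\pi_2$ \cite{DGM}. The cyclotomic trace identifies $K_n(\Z_2G)$ with $TC_n(\Z_2G)$ for $n\geq0$ \cite{HM}.\footnote{In \cite{HM} this is stated for continuous $K$-theory. For a maximal order, continuity is proved in \cite{SY}. The case of $\Z_2G$ follows because the fiber of the trace is nil-invariant \cite{DGM} and satisfies excision \cite{GH}.} Write $B_x^G=\Delta_x\act N_x$.

\begin{proposition}\label{prop:model}
There are maps $\lambda:X(B(H))\to TC(\Z_2H)$, natural in the marked group $H$, such that for every finite group $G$:
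\begin{itemize}
\item[(a)] the induced map $\bigoplus_xX_2(B_x)\to K_2(\Z_2G)$ is onto;
\item[(b)] the map $\lambda j:\bigoplus_x\KK(B_x)\to K_1(\Z_2G)$ is the natural map to $\bigoplus_x\KK(B_x^G)$ followed by an injection.
\end{itemize}
\end{proposition}

\begin{proof}
The components of $LBG$ correspond to conjugacy classes. Grouping them by their odd parts, up to squaring, splits \eqref{eq:BHM} into summands. For a marked group $H$, the part of $LBH$ belonging to $x$ is $(\Delta_x\times S)\act H$. The projection $H\to P$ maps it to $(\Delta_x\times S)\act P=LB(H)$. This map is $S^1$-equivariant, is a mod $2$ homology equivalence, and carries $\sq$ to $\varphi\sq$. Evaluation carries $\varphi\sq$ to $\varphi$. On the stable fiber of $\ev$ the map $\varphi\sq$ is nilpotent, so $\varphi\sq-1$ is invertible there. The summand is therefore the completion of $X(B(H))$. This defines $\lambda$.

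The group $K_2(\Z_2G)$ is a Frobenius module over $G_0(\Z_2G)\cong G_0(\Q_2G)$. By the Witt--Berman Theorem it is generated by induction from marked subgroups $\gp{y}\rtimes P$; see \cite[Chapter~11]{Oliver}. For $x\in\gp{y}$, the summand of such a group belonging to $x$ agrees with that of $\gp{x}\rtimes P$, since the centralizers involved differ only by normal subgroups of odd order. Finally, $\gp{x}P$ is conjugate into $H_x$. This proves (a).

A high power of $\sq$ maps $LBG$ into the components of odd order, and these form $\coprod_xB_x^G$. So the cokernel of \eqref{eq:BHM} on $\pi_2$ is $2$-locally the quotient of $\bigoplus_x\Omega_2(B_x^G)$ by the tori and the image of $\varphi-1$. This is $\bigoplus_x\KK(B_x^G)$, and it injects into $\pi_1$ of the fiber. This proves (b).
\end{proof}

For a $2$-group $S$ we have $X(BS)=Y(S)\vee\sus BS$. A natural map out of $\sus BS$ is determined by its value at $S=1$, and $Y_0(1)=0$. Hence $\lambda$ is the assembly map on the second summand, and there it factors through $K(\Z S)$.

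\begin{lemma}\label{lem:weight}
Let $H=\gp{x}\times S$, let $\omega$ be a faithful linear character of $\gp{x}$, and put $t=\sum_{y\in\Delta_x}\omega(y)$. Let $\omega_*:TC(\Z_2H)\to TC(\Z_2S)$ be induced by the bimodule $\Z_2[\omega]\otimes\Z_2S$, and let $\operatorname{pr}:\Delta_x\times BS\to BS$ be the projection. Then $\omega_*\lambda=t\,\lambda\operatorname{pr}_*$.
\end{lemma}

\begin{proof}
Let $D$ be the cyclotomic spectrum $\sus\Delta_x$, with trivial circle action and Frobenius lift $\varphi$. The module $\Z_2[\omega]$ is a summand of $\Z_2\gp{x}$, so it lifts to the $2$-complete sphere. Hence each side is obtained from a cyclotomic map $D\to\Sph$ by tensoring with $THH(\Sph[S])$, applying $TC$, and mapping to $TC(\Z_2S)$. As $D$ is self-dual, the homotopy classes of such maps form the group $TC_0(D)=X_0(\Delta_x)\otimes\Z_2$. Since $Y_0(1)=0$, they are determined by their effect on $\pi_0$. There the first map sends each element of $\Delta_x$ to its trace on $\Z_2[\omega]$, which is $t$. The second map does the same.
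\end{proof}

\section{Reduction to Basic Groups}\label{sec:basic}

Throughout this section $S$ is a $2$-group, and we compute $\rho\lambda$ on $X_2(BS)$.

For $g\in S$ and $u\in Y_1(C_S(g))$, the \textit{symbol} $g*u\in Y_2(S)$ is the product of $u$ with the Lie-framed circle of holonomy $g$. This circle represents $\eta+[g]$, which assembles to the unit $-g$. Therefore
\begin{equation*}
\lambda(g*u)=\{-g,\lambda u\},\qquad\gamma(g*u)=\sum a_h(g,h)\quad\text{if}\quad\gamma u=\sum a_h[h].
\end{equation*}

\begin{lemma}\label{lem:low}
Let $J=j(\ker(\Omega_3(S)\to H_3(S)))$. Then $32J=0$, and $J$ lies in the span of the symbols $g*u$ with $u\in Y_1(1)$. If $S$ is cyclic then $j\Omega_3(S)=J$.
\end{lemma}

\begin{proof}
The kernel is filtered by subquotients of $\Z/8$, $H_1(S;\F_2)$ and $H_2(S;\F_2)$, so it is killed by $32$. The map $j$ factors through $\pi_2(BS_+\wedge Y(1))$. By \eqref{eq:point}, the kernel of the map from this group to $H_3(S)$ is the image of $H_1(S;Y_1(1))$. That image is spanned by the elements $g*u-1*u$. If $S$ is cyclic, then $H_3(S)$ is generated by a lens space that is a circle bundle over $S^2$, and $j$ kills circle bundles.
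\end{proof}

\subsection{Cyclic Groups}

For $N=2^n\geq4$ let $C_N=\gp{\zeta}$ be the group of $N$-th roots of unity. Define $\psi:\HH_1(C_N)\to C_N$ by $\psi(g,1)=-g$ and $\psi(g,h)=1$ for $h\neq1$.

\begin{lemma}\label{lem:cyclic}
We have $\Gamma\lambda=\gamma$ on $Y_1(S)$, and $\rho_\Phi\lambda=(\psi\gamma)^{1+N/2}$ on $Y_2(C_N)$.
\end{lemma}

\begin{proof}
The first equation takes values in a torsion-free group, and $Y_1(S)\otimes\Q$ is generated by cyclic subgroups. So let $S$ be cyclic and $u\in Y_1(S)$. Identify $H_1(LBS)$ with the module of differentials of $\Z_2S$. Then the trace of a unit $v$ is $d\log v$, the circle transfer is $d$, and $\sq$ acts by $h\,d\log g\mapsto h^2d\log g$. By \eqref{eq:BHM},
\begin{equation*}
d\gamma u=(1-\sq)\,d\log\lambda u=d\,\Gamma\lambda u.
\end{equation*}
The last equality is checked by lifting $\lambda u$ to a power series. Thus the coefficient of $h$ in $\Gamma\lambda u-\gamma u$ is divisible by the order of $h$.

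Now $Y_1(S)=\ker(\HH_0(S)\to\Z/2\oplus S)$, so $u$ lifts along every surjection from a larger cyclic group. The orders of the preimages of an element $h\neq1$ tend to infinity, so its coefficient is zero. By naturality for $S\to1$, there is a constant $\kappa\in\frac12\Z_2$ with
\begin{equation*}
\Gamma\lambda u=\gamma u+\kappa\cdot(\text{augmentation of }\gamma u)\,[1].
\end{equation*}

Let $v$ be a unit of $\Z_2C_N$, let $a$ be the coefficient of $1$ in $\Gamma v$, and let $\nu\in1+N\Z_2$ be the norm of its image in $\Q_2(\zeta)$. The trace of $h\in C_N$ is $\pm N/2$ for $h=\pm1$ and is zero otherwise. Hence $\log\nu=Na$, and $(\nu-1)/N\equiv(1+N/2)a$ modulo $N$. The Artin--Hasse formula $(\zeta,v)=\zeta^{(\nu-1)/N}$ gives
\begin{equation}\label{eq:AH}
\rho_\Phi\{g,v\}=g^{(1+N/2)a}\qquad(g\in C_N).
\end{equation}
Choose $u$ with $\gamma u=[\zeta]+[\zeta^{-1}]$ and put $y=\zeta*u-1*u$. Then $\gamma y=0$, so $32y=0$ by Lemma~\ref{lem:low}. By \eqref{eq:AH}, $\rho_\Phi\lambda y=\zeta^{2\kappa(1+N/2)}$. Thus $N$ divides $64\kappa$ for all $N$, and $\kappa=0$. This proves the first equation, and the second on symbols.

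Modulo the images of symbols, $\HH_1(C_N)$ is a quotient of $\Omega_1(C_N)\otimes\Omega_1(C_N)$ in which $[\zeta]\otimes([\zeta]+\eta)=0$. It is therefore generated by $\eta\otimes\eta$, $\eta\otimes[\zeta]$ and $[\zeta]\otimes\eta$. The last two vanish on passing to $C_{2N}$, and $\tot(\eta\otimes\eta)\neq0$. With Lemma~\ref{lem:low}, this shows that every element of $Y_2(C_N)$ becomes a sum of symbols in $Y_2(C_{2N})$. On faithful summands, $\Ind:\mu(C_N)\to\mu(C_{2N})$ is the injection $\zeta\mapsto\zeta^{1+N/2}$. The second equation follows.
\end{proof}

\subsection{Restriction}

A finite covering of a circle bundle is again a circle bundle. So passing to coverings defines transfers $\tr:Y_n(S)\to Y_n(S_0)$ for $S_0\leq S$, and likewise on $\HH_n$ and $\Omega_n$. They satisfy the Mackey formula, and $\tr T=\sum_OT_O$ in the notation of Subsection~\ref{subsec:Psi}. For $\chi:S_0\to C_N$ we have
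\begin{equation}\label{eq:det}
\psi(\chi_*\tr(g,h))=\det\big(-g\mid(\Ind_{S_0}^S\chi)^h\big).
\end{equation}
Indeed, an orbit contributes $h$-fixed vectors only if $\chi(h^\ell)=1$. In that case $g$ permutes $k$ lines cyclically, and $-g$ has determinant $-\chi(g^kh^i)$ on their sum.

\begin{lemma}\label{lem:wreath}
Let $A$ be a $2$-group, let $W_0=A\times A$, and let $W=W_0\rtimes\gp{\pi}=A\wr C_2$.
\begin{itemize}
\item[(a)] The class of $2$-groups for which $\Omega_2$ is generated by tori is closed under direct products and under $A\mapsto W$.
\item[(b)] The group $Y_2(W)$ is generated by $j\Omega_3(W)$, the symbols $g*u$ with $g\in W_0$, and the images of $Y_2(W_0)$ and of $Y_2(\gp{c})$ for $c\notin W_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\widetilde\Omega_2(A\times A')=\widetilde\Omega_2(A)\oplus\widetilde\Omega_2(A')\oplus(A^{ab}\otimes A'^{ab})$, and the last summand lies in the span of the tori. The $\gp{\pi}$-module $\widetilde\Omega_1(W_0)$ is induced. So the spectral sequence of the split extension gives
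\begin{equation}\label{eq:wr}
\Omega_2(W)=\Omega_2(C_2)\oplus\widetilde\Omega_2(W_0)/(1-\pi).
\end{equation}
This proves (a).

For (b), let $U\leq\HH_1(W)$ be generated by the images under $\gamma$ of the listed elements. We must show that $U=\ker(\tot)$. An element outside $W_0$ is conjugate to some $(k,1)\pi$. An element of $W_0$ commuting with $(k,1)\pi$ has the form $(a,a)$, which is the square of $(a,1)\pi$.

Consider a torus $(g,h)$ not contained in $W_0$. If $h\notin W_0$, we may assume that $g\in W_0$, since $(g,h)=(gh,h)$ in $\HH_1$. Then $g=c^2$ with $c\notin W_0$. As $[h]+[1]-[c]-[c^{-1}h]$ lies in $\gamma Y_1(C_W(g))$, we get
\begin{equation*}
(g,h)\equiv(g,c)+(g,c^{-1}h)-(g,1)\pmod U.
\end{equation*}
If $h\in W_0$, then $h=c^2$ with $c\notin W_0$, and $(g,h)=(c,h)+(c^{-1}g,h)-(1,h)$. In both cases the first term lies in $\gp{c}$ and the others lie in $W_0$. The tori $(1,1)$ and $(c,1)$ generate $\Omega_2(\gp{c})$, and $(c,1)=(\pi,1)+(\pi c,1)-(1,1)$. Thus $\HH_1(W)/U$ is generated by $\HH_1(W_0)$ and the element $(\pi,1)$ of order $2$.

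Projection to $C_2$ shows that an element of $\ker(\tot)$ is congruent to the image of some $a\in\HH_1(W_0)$. By \eqref{eq:wr}, $\tot a=(1-\pi)(z_1,z_2,z_{12})$ in the above decomposition of $\widetilde\Omega_2(W_0)$. Projection to the first factor shows that $z_1-z_2$ lies in the span of the tori. So there is $a'\in\HH_1(W_0)$ with $\tot a'=(z_1-z_2,0,z_{12})$. Then $a-(1-\pi)a'$ lies in $\gamma Y_2(W_0)$ and has the same image in $\HH_1(W)$ as $a$.
\end{proof}

\begin{proposition}\label{prop:res}
If $S_0\leq S$ and $y\in Y_2(S)$, then $\rho\lambda(\tr y)$ and $\Res^S_{S_0}\rho\lambda(y)$ have the same image in $C(S_0)$.
\end{proposition}

\begin{proof}
We may assume that the index is $2$. Take $A=S_0$ in Lemma~\ref{lem:wreath}. Both $\tr$ and $\Res$ are composed of the standard embedding $S\to W$, the passage to $W_0$, and the first projection. So it suffices to treat $W_0\leq W$, and we check the four kinds of generators.

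On the image of $Y_2(W_0)$ both maps are given by $1+\pi$.

For the image of $Y_2(\gp{c})$, the Mackey formula and deflation reduce us to the faithful summands for $C_N\leq C_{2N}$ with $N\geq4$. There $\Res$ is the squaring map. By \eqref{eq:det}, $\psi\circ\tr=\psi^{2+N}$. The two sides agree by Lemma~\ref{lem:cyclic}, since $(2+N)(1+N/2)\equiv2(1+N)$ modulo $2N$.

The natural map $\lambda j$ is determined by its value at the trivial group. It is therefore assembly followed by multiplication with a fixed element of $TC_{-1}(\Z_2)$. Assembly carries $\tr$ to restriction, and restriction is linear over $TC_*(\Z_2)$. This deals with $j\Omega_3(W)$.

Finally let $g\in W_0$, $L=C_W(g)$ and $u\in Y_1(L)$. We may assume that $L_0=L\cap W_0$ has index $2$ in $L$, and work with $L_0\leq L$. We have $\tr(g*u)=g*\tr u$ and $\Res\{-g,\lambda u\}=\{-g,\Res\lambda u\}$. By Theorem~\ref{thm:oliver}(c) and Lemma~\ref{lem:cyclic}, the elements $\lambda\tr u$ and $\Res\lambda u$ differ by a trivial unit and an element of $SK_1(\Z_2L_0)$. The symbol of $-g$ with the former comes from $K_2(\Z L_0)$. Its symbol with the latter vanishes in $K_2(\Q_2L_0)$. Both are zero in $C(L_0)$.
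\end{proof}

\subsection{Quaternion Groups and Permutation Modules}

\begin{lemma}\label{lem:quat}
Let $Q$ be a generalized quaternion group and let $y\in Y_2(Q)$ realize the cycle $(b,0,\sum n_TT)$. Then
\begin{equation*}
\rho_\Phi\lambda(y)=c\Big(b+\sum n_T\hat z_T\Big)+\sum n_Ts(T).
\end{equation*}
\end{lemma}

\begin{proof}
For $A\leq Q$, let $\NN(A)$ be the bordism group of framed $3$-manifolds over $BA$ bounded by a specified combination of tori. Write $e$ and $s$ for the two terms on the right. We regard them and $\rho_\Phi\lambda$ as homomorphisms $\NN(Q)\to\F_2$.

Let $A$ be cyclic. Then $e=0$ on $\NN(A)$, and we claim that $\rho_\Phi\lambda=s$ there. We may assume that $A$ is maximal cyclic. A faithful linear character of $A$ induces to a sum of $[Q:A]/2$ faithful irreducible characters. If $[Q:A]>2$, both sides therefore vanish. If $[Q:A]=2$, then by Lemma~\ref{lem:cyclic} the map $\rho_\Phi\lambda$ counts the tori $(g,1)$ that generate $A$. So $\rho_\Phi\lambda+s$ counts all tori that generate $A$. This number is $\sum n_T(q_T(0)+q_T(u))=0$, where $0\neq u\in H^1(A;\F_2)$.

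In particular $\rho_\Phi\lambda$ kills the symbols $g*u$ with $u\in Y_1(1)$, since $\gamma u$ is even. By Lemma~\ref{lem:low} there is $\kappa\in\F_2$ with $\rho_\Phi\lambda=\kappa e$ on closed manifolds.

For $a,a'\in Q$ choose a framed surface $\Sigma$ over $BQ$ bounded by Lie-framed circles, with holonomies $a,a'$ taken positively and $aa',1$ taken negatively. For $h\in Z(Q)$ let $M_h(a,a')=\Sigma\times S^1$, where the fiber has holonomy $h$. This whole manifold is a circle bundle, so it is zero in $Y_2(Q)$. On $M_1(a,a')$ we have $s=0$. We also have $e=0$, because filling its boundary with solid tori gives $\partial(\Sigma\times D^2)$.

The groups $\NN(A)$ with $A$ cyclic, the closed manifolds and the $M_1(a,a')$ generate $\NN(Q)$. Indeed, the first allow us to replace any boundary by a combination of tori $(a,1)$. Modulo $2(1,1)$ and the boundaries of the $M_1(a,a')$, these combinations form the group $\Z/2\oplus Q^{ab}$, which maps isomorphically onto $\Omega_2(Q)$. Hence $\rho_\Phi\lambda=\kappa e+s$.

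Now let $\gp{a}$ have index $2$, let $a'\notin\gp{a}$, and let $h$ be the central involution. On $M_h(a,a')$, three tori contribute to $s$ if $|Q|=8$, and one contributes otherwise. Thus $0=\kappa e+1$, and $\kappa=1$.
\end{proof}

\begin{proposition}\label{prop:untwisted}
Let $\widetilde B\to BS$ be a finite covering with a functor $\alpha$ to $B\ov S$, where $\ov S$ is basic. Let $\Defres:K_2(\Z_2S)\to K_2(\Z_2\ov S)$ be the sum, over the components of $\widetilde B$, of restriction followed by $\alpha_*$. Define $\Psi$ by \eqref{eq:cx}, \eqref{eq:qu} or \eqref{eq:re}, with $\varphi=1$. Then $\rho_\Phi\Defres\lambda$ takes the value $\Psi(\xi)$ on a realization in $Y_2(S)$ of a cycle $\xi=(b,0,\tau)$. On the summand $\Omega_2(S)$ it is $w_E$ if $\ov S$ is real, and zero otherwise.
\end{proposition}

\begin{proof}
Suppose that $\ov S$ is not real. Then $\mu_F$ is a summand of $C(\ov S)$, so the map kills $\Omega_2(S)$, which comes from $K_2(\Z S)$. The covering of a realization of $\xi$ realizes $(\bar b,0,\sum\bar n_TT)$. By Proposition~\ref{prop:res} we may therefore assume that $\widetilde B=BS=B\ov S$. Lemmas~\ref{lem:cyclic} and~\ref{lem:quat} cover the cyclic and quaternion groups.

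If $\ov S$ is semidihedral of order $2N$, then a faithful irreducible character restricts to $C_N$ as $\chi+\chi^{N/2-1}$. So restriction is injective on $\mu_F=\{\pm1\}$. The formula follows from Proposition~\ref{prop:res}, Lemma~\ref{lem:cyclic} and \eqref{eq:det}.

Suppose that $\ov S$ is real. The module $\Phi$ contains each faithful irreducible character once, so it induces an isomorphism $\mu_F\to\mu(1)$. Our map is therefore the map to $\mu(1)$ induced by the virtual permutation module of $E$. By additivity we may assume that $E=S/S_0$.

The group $K_2(\Z)$ is generated by the image of $\eta^2$ and maps isomorphically to both $\mu(1)$ and $\pi_2KO$. Hence the value on $\Sigma\in\Omega_2(S)$ is the mod $2$ index of $\Sigma$ twisted by the real permutation bundle. This index and $w_E$ are additive in the bundle, and they agree on line bundles. Line bundles generate $KO(\Sigma)$ once handles have been added to $\Sigma$. So the value is $w_E$.

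On $Y_2(S)$ the map factors through $TC_2(\Sph)$, which injects into $THH_2(\Sph)=\Omega_2(1)$ by \eqref{eq:point}. On $THH$, restriction is the transfer for the covering $LBS_0\to LBS$ \cite{Schlichtkrull,LM}. The fiber of this covering over a loop $h$ is $E^h$. By \eqref{eq:BHM}, the image of $y\in Y_2(S)$ in $\Omega_2(LBS)$ is $\sum_{0\leq k<K}\sq^k\trf(\gamma y)$ for all large $K$. Take $K$ even. The term $\sq^k\trf(g,h)$ is covered by one Lie-framed torus for each orbit of $\gp{g,h}$ on $E^{h^{2^k}}$. An orbit in which $h$ has cycles of length $2^i$ is thus counted $K-i$ times. Modulo $2$ the total is $\psi_E(\tau)$.
\end{proof}

\section{The Structure of $SK_1(\Z G)$}

We return to a marked group $H=\gp{x}\rtimes P$. In general $X_2(B(H))$ is not generated by the subgroup $\gp{x}\times S$, to which Section~\ref{sec:basic} applies. We get around this by enlarging $H$.

\begin{lemma}\label{lem:enlarge}
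Let $V$ be a simple $\Q_2H$-module. There are a morphism of marked groups $H\to H'=\gp{\bar x}\rtimes P'$, a subgroup $P_V'\leq P'$, and a morphism $\gp{\bar x}\rtimes P_V'\to\ov H$ extending the given one, such that $P/P_V\to P'/P_V'$ is bijective and $\Omega_2(B(H'))$ is generated by tori.
\end{lemma}

\begin{proof}
Consider the biset $\Xi=P\times_{P_V}\ov P$, which is free as a right $\ov P$-set. The actions of $P$ and $\ov P$ on $\gp{\bar x}$ give a map $a:\Xi\to\operatorname{Aut}\gp{\bar x}$. Let $P''$ be the group of automorphisms $f$ of the $\ov P$-set $\Xi$ for which $a(f(v))a(v)^{-1}$ does not depend on $v$. It acts on $\gp{\bar x}$ through this constant. The kernel of the action is a direct product of wreath products of $\ov S$ with symmetric groups.

Let $P'$ be a Sylow $2$-subgroup of $P''$ containing the image of $P$, and let $P_V'$ be the stabilizer in $P'$ of the orbit $1\times\ov P$. The action on this orbit gives $P_V'\to\ov P$. The group $C_{P'}(\bar x)$ is a product of groups $\ov S\wr C_2\wr\dots\wr C_2$. Now $H_2(\ov S)=0$ unless $\ov S$ is dihedral, in which case it is generated by a four-group. So Lemma~\ref{lem:wreath}(a) applies.
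\end{proof}

\begin{theorem}\label{thm:recip}
Let $H$ be a marked group and $B=B(H)$. If $y\in X_2(B)$ realizes a cycle $\xi$, then $\rho\lambda(y)=\Psi_H(\xi)$. Moreover $\lambda j\Omega_2(B)\subseteq SK_1(\Z_2H)$. If $y\in X_2(B;\Z/m)$ realizes $\xi$, where $\partial\xi=m\sigma'$, then $\rho\lambda(y)=\Psi_H(\xi)$ in $\mu(H)/m$.
\end{theorem}

\begin{proof}
We treat one simple module $V$ at a time. The $V$-component of $K_*(\Q_2H)$ is computed by $\Defres^H_{\ov H}$, and this map factors through the group $H'$ of Lemma~\ref{lem:enlarge}. So does $\Psi_V$, since the covering $\widetilde B$ and the functor $\alpha$ are pulled back from $B(H')$. We may therefore assume that $\omega$ is faithful on $\gp{x}$ and that $\Omega_2(B)$ is generated by tori.

Then $j\Omega_2(B)=0$, which proves the second assertion. For the third, write $\sigma'=\partial\xi'$. The cycle $\xi-m\xi'$ has a realization that reduces to $y$. So only the first assertion remains.

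Let $\xi=(b,\sigma,\tau)$ be a cycle. Choose $\beta=(b',0,\tau')$ with $\partial\beta=\sigma$ and put
\begin{equation*}
\xi_1=(0,\sigma,0)+(1-\varphi)\beta,\qquad\xi_0=\xi-\xi_1.
\end{equation*}
Both are cycles. If $M$ is a bordism between $\sigma$ and $\tau'$ corresponding to $b'$, then $M-\varphi M$ gives a realization $y_1$ of $\xi_1$. The difference $y_0=y-y_1$ realizes $\xi_0$ and comes from $Y_2(B)$.

Each component of $B$ is equivalent to a component of $\Delta_x\times BS$, so $y_0$ and $M$ lift to this groupoid. Thus $y_0$ and $y_1$ come from the subgroup $\gp{x}\times S$. Under $\operatorname{pr}_*$ the lift of $y_0$ goes to the same manifold in $Y_2(S)$. The lift of $y_1$ goes to $\sigma$ in the summand $\Omega_2(S)$, because the two copies of $M$ cancel.

By the Mackey formula, the $V$-component of $\rho$ on $K_2(\Z_2[\gp{x}\times S])$ is $\iota_V\rho_\Phi\Defres\omega_*$. Here $\Defres$ is defined by the restriction of $\widetilde B$ to $BS$. Lemma~\ref{lem:weight} and Proposition~\ref{prop:untwisted} now show that its value on $\lambda y_0$ is $t_V\iota_V\Psi_V(\xi_0)$. Its value on $\lambda y_1$ is $t_V\iota_Vw_E(\sigma)$ in the real case and zero otherwise. It remains to check that $\Psi_V(\xi_1)$ is $w_E(\sigma)$ or zero accordingly.

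In the complex case this holds because \eqref{eq:cx} is invariant under $\varphi$. In the quaternionic case we take for $\hat z$ the chain obtained from $\bar b'$ by filling in the tori that cover $\tau'$. Then all terms of \eqref{eq:qu} cancel.

In the real case we must show that $\psi_E(\varphi T)-\psi_E(T)=\epsilon(\alpha\tr z_T)$ for every torus $T$. Put $\Theta=\varphi^*\ov E-\ov E$. Its permutation representation is zero, so the signed number of orbits of any subgroup on $\Theta$ is zero. Over an orbit $O$, the lengths of the cycles of $h$ are $\ell$ times those of $h^\ell$. The terms $\log_2\ell$ therefore cancel, and the left side equals $\sum_O\psi_\Theta(\alpha T_O)$.

So it suffices to show that, on a component where $\Theta\neq0$, the value of $\psi_\Theta$ on a torus is the class of that torus in $H_2(\ov S)=\Z/2$. If the torus generates a cyclic group, then $\Theta$ restricts to zero and both vanish. Otherwise it generates a four-group $A$ and its class is nonzero. In that case $\Theta$ restricts to
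\begin{equation*}
\pm(A/A_1+A/A_2+A/A_3-A/1-2\,A/A),
\end{equation*}
where the $A_i$ are the subgroups of order $2$. An involution acts nontrivially on $A/1$ and on exactly two of the $A/A_i$. Hence $\psi_\Theta=1$.
\end{proof}

We can now prove Theorem~\ref{thm:intro}. Up to equivalence, the functor $B_x\to B_x^G$ is a covering of odd degree $[N_x:P_x]$. Its transfer in homology commutes with $\varphi$ and carries tori to sums of tori. Let $\KK'\leq\bigoplus_x\KK(B_x)$ be the image of $\bigoplus_x\KK(B_x^G)$ under these transfers.

\begin{theorem}\label{thm:main}
For every finite group $G$ we have $Cl_1(\Z G)_{(2)}\cong C(G)/\sum_x\Psi_x(\ker\partial)$, and there is an exact sequence
\begin{equation*}
0\to Cl_1(\Z G)_{(2)}\to\WW(G)\to\bigoplus_x\KK(B_x)\to0.
\end{equation*}
The preimage of $\KK'$ is a direct summand of $\WW(G)$ and is isomorphic to $SK_1(\Z G)_{(2)}$.
\end{theorem}

\begin{proof}
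By Proposition~\ref{prop:model}(a) and Theorem~\ref{thm:recip}, the image of $K_2(\Z_2G)$ in $C(G)$ is $\sum_x\Psi_x(\ker\partial)$. The first isomorphism follows from \eqref{eq:oliver}, and the exact sequence follows from the definition of $\WW(G)$.

The transfer followed by the projection to $\KK(B_x^G)$ is multiplication by an odd integer. So $\KK'$ maps isomorphically onto $\bigoplus_x\KK(B_x^G)$. By Proposition~\ref{prop:model}(b) and Theorem~\ref{thm:recip}, this group embeds in $SK_1(\Z_2G)$. By Theorem~\ref{thm:oliver}(b) the two groups have the same order. Thus
\begin{equation*}
\lambda j:\bigoplus_x\KK(B_x)\to SK_1(\Z_2G)
\end{equation*}
is a split surjection that restricts to an isomorphism on $\KK'$.

Suppose that the class of $\sigma'\in\ZZ(B_x)$ in $\KK(B_x)$ is killed by $m$, say $m\sigma'=\partial\xi$. Then $m\sigma'=-\Psi_x(\xi)$ in $\WW(G)$. By Theorem~\ref{thm:recip} and Lemma~\ref{lem:ext}, this element also represents $\delta_m(\lambda j\sigma')$ for the extension $SK_1(\Z G)_{(2)}$, up to a universal sign. Hence $\WW(G)$ is isomorphic, over $\bigoplus_x\KK(B_x)$, to the pullback of $SK_1(\Z G)_{(2)}$ along $\lambda j$. The remaining assertions follow.
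\end{proof}

We close with two examples. The first agrees with known results (compare \cite{ADOS} and \cite[Chapter~13]{Oliver}). The second shows the effect of a nontrivial action of $P_x$ on $\Delta_x$.

\begin{example}\label{ex:product}
Let $S$ be a $2$-group. Let $I_f(S)\leq\mu(S)$ be generated by the images under $\rho\lambda$ of $Y_2(S)$, of the tori in $\Omega_2(S)$, and of $f\Omega_2(S)$. It depends only on the parity of $f$. If $2$ has order $f$ modulo an odd prime $p$, then $C(C_p\times S)=C(S)\oplus\mu(S)$. The relations are $(a,(p-1)a)$ with $a\in I_1(S)$ for $x=1$, and $(a,-a)$ with $a\in I_f(S)$ for $x\neq1$. Therefore
\begin{equation*}
Cl_1(\Z[C_p\times S])_{(2)}\cong Cl_1(\Z S)\oplus\mu(S)/I_f(S).
\end{equation*}
At a real linear character $u\in H^1(S;\F_2)$, formula \eqref{eq:re} has $\psi_E(g,h)=u(h)$ and $w_E=q(u)$. For $S=C_2^k$ the group $I_f(S)$ thus consists of the functions of $u$ of degree at most $2$. The quotient has dimension $2^k-1-k-\binom k2$ over $\F_2$.
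\end{example}

\begin{example}\label{ex:twisted}
Let $S$ be a group of class $2$ and order $2^9$ with $S^{ab}=\F_2^4$, whose commutator map is the projection of $\Lambda^2\F_2^4$ modulo $e_1\wedge e_2+e_3\wedge e_4$. This bivector lies in the image of $H_2(S)$ and is indecomposable. So every $q_T$ is affine, while some $q_\Sigma$ is not.

Let $G=(C_3\rtimes C_4)\times S$, where $C_4$ inverts $C_3$. Let $\nu$ be a linear character of order $4$ of the first factor, and let $\chi$ be its faithful irreducible character. To $a\in C(G)$ attach the function $f_a$ on $H^1(S;\F_2)$ whose value at $u$ is the sum, modulo $2$, of the coordinates of $a$ at $\nu u$ and $\chi u$.

This function vanishes if $a$ is induced from $C_4\times S$. By Example~\ref{ex:product} it is affine if $a$ comes from $K_2(\Z_2[C_6\times S])$. For $x$ of order $3$, however, $\varphi$ is naturally isomorphic to the identity of $B_x$. Hence every $\sigma=(z,q)$ coming from $S$ occurs in a cycle $\xi=(b,\sigma,0)$. The function attached to $\Psi_x(\xi)$ is $q$, which need not be affine. Thus the relations defining $Cl_1(\Z G)_{(2)}$ are not generated by those induced from elementary subgroups.
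\end{example}

\end{document}
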